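\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cH}{\mathcal H}\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\sU}{\mathsf U}\newcommand{\sT}{\mathsf T}\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}\newcommand{\sZ}{\mathsf Z}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}\newcommand{\bM}{\mathbf M}
\newcommand{\bU}{\mathbf U}
\newcommand{\Ball}{\operatorname{Ball}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}\newcommand{\cl}{\operatorname{cl}}
\newcommand{\E}{\mathbf E}
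\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{An FPTAS for Counting Proper $(\Delta+1)$-Colorings\\ on Graphs of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every fixed $\Delta$ and every fixed $q\ge\Delta+1$, we give a deterministic fully polynomial-time approximation scheme (FPTAS) for the number of proper $q$-colorings of a graph of maximum degree $\Delta$. This is the conjectured range, down to the uniqueness threshold of the regular tree. Lu, Yang, Zhang and Zhu reached it for $\Delta=3$, whereas for large $\Delta$ the best previous FPTAS needed $q\ge1.809\Delta$. Our algorithm uses neither strong spatial mixing nor a zero-free region. It starts from a spectral gap, which follows from a recent inequality of Mizgerd. It represents the uniform distribution on colorings by matrices of polynomial size, and repairs these matrices by a Newton step each time an edge is added.
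\end{abstract}

\section{Introduction}
How many colors are needed before the proper colorings of a graph of maximum degree $\Delta$ can be counted approximately in polynomial time? A well-known conjecture says that $q=\Delta+1$ colors suffice. From this value on, greedy coloring always succeeds and the Gibbs measure on the $\Delta$-regular tree is unique~\cite{Jon}. For even $q$ with $4\le q<\Delta$ the problem is NP-hard~\cite{GSV}.

Randomized algorithms come from Markov chains. Jerrum's condition $q>2\Delta$~\cite{Jer} was relaxed to $q>11\Delta/6$ by Vigoda~\cite{Vig}, and further in~\cite{CDMPP,CV}. Very recently, Boban et al.~\cite{Bob} proved optimal mixing for $q\ge(1+\delta)\Delta$ and large $\Delta$. Mizgerd~\cite{Miz} proved rapid mixing of the Glauber dynamics for all $q\ge\Delta+2$, and he reports an independent proof by Shi and Shao.

Deterministic algorithms have stayed far from the threshold. The correlation decay method was applied to colorings by Gamarnik and Katz~\cite{GK} and reached $q\ge2.581\Delta+1$ in~\cite{LY}. Zero-free regions gave $q\ge2\Delta$~\cite{LSS}, then $q\ge1.998\Delta$~\cite{BBR} and $q\ge11\Delta/6$~\cite{SS}. The best bounds we know for general graphs are those of Chen, Feng, Guo, Zhang and Zou~\cite{CFGZZ}. Using coupling independence, they obtain $q\ge(11/6-\varepsilon_0)\Delta$ with $\varepsilon_0\approx10^{-5}$, and $q\ge1.809\Delta$ when $\Delta\ge125$. The value $q=\Delta+1$ was attained in one nontrivial case: Lu, Yang, Zhang and Zhu~\cite{LYZZ} gave an FPTAS for four-colorings of graphs of maximum degree three.

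\subsection{Our Results}
We extend the theorem of~\cite{LYZZ} to every degree.

\begin{theorem}\label{thm:main}
For all fixed integers $\Delta$ and $q\ge\Delta+1$, there is an FPTAS for the number of proper $q$-colorings of graphs of maximum degree at most $\Delta$.
\end{theorem}

This is a special case of a statement about lists.

\begin{theorem}\label{thm:list}
Fix $q$. There is a deterministic algorithm which, given an $n$-vertex graph, lists $L(v)\subseteq[q]$ with $|L(v)|\ge\deg(v)+1$, and $0<\varepsilon<1/2$, computes the number of proper list colorings within a factor $1\pm\varepsilon$ in time $(n/\varepsilon)^{O_q(1)}$.
\end{theorem}

There is no condition on the girth or on the size of $\Delta$, and the proof needs no computer verification. As in the general results above, the exponent depends on $q$. Ours is very large. We make no claim about unbounded degrees or about $q=\Delta$.

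\subsection{Our Techniques}
Our one substantial external input is Mizgerd's three-color inequality. It yields a spectral gap for lists of size $\deg+1$ under every boundary condition. A gap controls influences in $\ell^2$, while the deterministic methods above need control in $\ell^1$. We overcome this difference in three steps.

First, we encode the uniform distribution as a unit vector $\Omega$. We construct a local circuit of bounded depth that fixes $\Omega$ and shrinks the Dirichlet energy of every vector, by moving excitations into auxiliary registers. We call it a \emph{cooling circuit}. It is assembled from sparse layers of vertices. Adding a layer increases the amount of energy that the circuit may push onto other vertices. After each layer, a slow interpolation brings this amount back to a fixed constant.

Second, we describe a vector by the record that it leaves in the auxiliary registers under repeated cooling. For the vectors we need, the length of a shortest tour through this record has exponential tails. Only polynomially many records have logarithmic length, so local operators can be stored as matrices of polynomial size.

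Third, we keep the errors in these matrices from accumulating. A convex program enforces their algebraic relations to second order, on short records only. Through the cooling circuit, the corrected matrices then satisfy the relations on the whole space. There, every first-order error is a change of basis and has no effect on the output. An error $\eta$ thus becomes $\mathrm{poly}(n/\varepsilon)\,\eta^2$.

The algorithm is classical, but it borrows several ideas from quantum computation. These are the encoding of a distribution by its square root~\cite{AT}, dissipative state preparation~\cite{VWC}, adiabatic transport~\cite{Kato}, and polynomial transformation of singular values~\cite{GSLW}. Alternating extension, convex programming and error reduction recalls~\cite{LVV}. Our interpolation resembles a localization scheme~\cite{CE} run backwards. The averaging argument in Lemma~\ref{lem:rigid} is the standard one for approximate representations; see~\cite{Kaz}.

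\section{Preliminaries and the Cooling Circuit}\label{sec:prelim}
\paragraph{List coloring.}
Fix an instance $G=(V,E)$, $L$ of Theorem~\ref{thm:list}. By adding colors that occur in no list, we assume that $q\ge4$ is a power of two. The words \emph{constant} and \emph{bounded}, and the symbols $C$ and $O(\cdot)$, refer to quantities that depend only on $q$ and on parameters that are eventually fixed in terms of $q$.

We impose the edges one at a time, and call those already imposed \emph{active}. The \emph{constraints} are the lists and the active edges. Distances, balls and neighborhoods $N(v)$ always refer to $G$. Any coloring of $V\setminus B$, proper or not, extends greedily to $B$ so that all constraints involving $B$ hold.

Activating an edge $uv$ multiplies the number of proper colorings by $p=\Pr[\sigma_u\ne\sigma_v]$, the probability being taken before activation. We have $p\ge1/2$, because $u$ then always has two available colors. It therefore suffices to compute each $p$ with additive error at most $\varepsilon/(Cn)$.

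\paragraph{Vectors and energy.}
Let $\cH=(\mathbb R^q)^{\otimes V}$, with orthonormal basis indexed by all $\sigma\in[q]^V$. Its tensor factors are the \emph{color registers}. Throughout, vectors may carry additional tensor factors on which the operators in question act trivially.

For $B\subseteq V$ and $\tau\in[q]^{V\setminus B}$, let $\Omega_B^\tau$ be the normalized sum of the extensions of $\tau$ that satisfy all constraints involving $B$. Let $P_B$ be the orthogonal projection onto the span of these vectors. We call vectors in its range \emph{$B$-cold}, and write $\Omega=\Omega_V$. The operator $P_B$ acts only on $B$ and its neighbors, and $P_BP_{B'}=P_{B'}$ for $B\subseteq B'$.

Put $r=2q^2+2$. For $W\subseteq V$ and $v\in W$, define
\[
B_v=\Ball(v,r-2)\cap W,\qquad h_v=1-P_{B_v},\qquad
\cE_W(\psi)=\Bigl(\sum_{v\in W}\|h_v\psi\|^2\Bigr)^{1/2}.
\]
Unless another $W$ is specified, we take $W=V$. For a function $g$ on colorings, $\|h_v(g\Omega_W^\tau)\|^2=\E\Var_{B_v}g$, where $\Var_B$ is the variance given the colors outside $B$.

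\paragraph{The spectral gap.}
Consider a uniform proper coloring of a graph with some \emph{marked} vertices. For a pair $\alpha$ of colors, condition on the set of vertices colored from $\alpha$ and on all other colors. Each component of this set then carries an independent uniform sign. A function $f$ has Fourier coefficients $\hat f_\alpha(S)$ in these signs, indexed by sets $S$ of components.

If $S$ contains a tree without marked vertices, let $T_S$ be a smallest one, with ties broken in a fixed order, and let $t_S=|T_S|$. The operator $\cL_\alpha$ multiplies the character of such an $S$ by $1/t_S$ and annihilates all other characters. Sums over $S$ run over the sets for which $T_S$ exists, and $\partial T$ denotes the edge boundary of $T$.

\begin{lemma}[{Mizgerd \cite[Lemma 2.2]{Miz}}]\label{lem:miz}
For uniform proper three-colorings of any finite three-colorable graph, any set of marks and any real function $f$,
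\[
\E\Bigl(\sum_\alpha\cL_\alpha f\Bigr)^2\ \ge\ \E\sum_{\alpha,S}\frac{t_S+2-|\partial T_S|}{2t_S^2}\,\hat f_\alpha(S)^2 .
\]
\end{lemma}

\begin{lemma}\label{lem:gap}
There is a constant $\gamma_0>0$ such that $\cE_W(\psi)^2\ge\gamma_0\|(1-P_W)\psi\|^2$ for all $W$ and $\psi$.
\end{lemma}
\begin{proof}
Each $h_v$ preserves the colors outside $W$ and the set of violated constraints. If a violated constraint involves $v\in W$, then $h_v$ acts as the identity. So it suffices to prove $\Var f\le C\sum_v\E\Var_{B_v}f$ for the list coloring instance on $W$ induced by a boundary condition.

Add a marked $q$-clique, and join $v$ to its $i$th vertex whenever $i$ is missing from the list of $v$. Unmarked vertices now have degree at most $q-1$. List colorings correspond to colorings in which the $i$th clique vertex has color $i$.

Let $\cL=\sum_\alpha\cL_\alpha$. We first argue as in \cite[Theorem 2.1]{Miz}. The operators of disjoint pairs commute and are positive semidefinite. Hence
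\[
\cL^2\succeq\sum_{|\Gamma|=3}\Bigl(\sum_{\alpha\subset\Gamma}\cL_\alpha\Bigr)^2-(q-3)\sum_\alpha\cL_\alpha^2 .
\]
Apply Lemma~\ref{lem:miz} to the subgraph colored from each triple $\Gamma$. The total coefficient of $\hat f_\alpha(S)^2$ is $((q-2)t_S+2-|\partial T_S|)/(2t_S^2)$. This is at least $1/(2t_S)$, since $|\partial T_S|\le(q-1)t_S-2(t_S-1)$. Thus $\cL^2\succeq\cL/2$.

Next, flips of unmarked trees connect all list colorings. We give the vertices their target colors in turn, never changing a finished vertex. Call an unmarked vertex \emph{frozen} if it cannot be recolored; it then sees every other color exactly once. To give $v$ the color $i$, first recolor its unfrozen neighbors of color $i$. If no neighbor of color $i$ remains, recolor $v$. If one remains, it forms a two-colored component with $v$, which we flip. If several remain, then $v$ is not frozen. We recolor $v$, give its old color to these neighbors, and give $v$ the color $i$.

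It follows that $\Var f\le2\,\E[f\cL f]$ on list colorings. By Parseval's identity, the sets with $t_S>2q^2$ contribute at most $\frac14\Var f$ to $\E[f\cL f]$. The others contribute at most the sum, over $\alpha$ and unmarked tree components $T$ with $|T|\le2q^2$, of the expected squared change of $f$ when $T$ is flipped. For fixed $\alpha$ and $T$, this flip is a measure-preserving involution inside $B_v$, for any $v\in T$. Its term is therefore at most $4\,\E\Var_{B_v}f$. Each $v$ lies in boundedly many sets $T$.
\end{proof}

\paragraph{Circuits.}
An \emph{ancilla} is a register of bounded dimension, placed at a vertex, with a distinguished basis vector $e_0$. We also write $e_0$ for a tensor product of such vectors.

\begin{definition}
A \emph{gate for $W$} is an orthogonal map on the registers in a ball of bounded radius. It must preserve the colors outside $W$. For some $B\subseteq W$ in the ball, it must also fix every $B$-cold vector whose ancillas in the ball are in state $e_0$. A \emph{circuit for $W$} consists of boundedly many layers of disjoint gates. A family of circuits indexed by $W$ is \emph{local} if the positions of the gates do not depend on $W$, and each gate depends only on the part of $W$ within bounded distance.
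\end{definition}

When no ancilla state is specified, $\sC\psi$ means $\sC(\psi\otimes e_0)$. When circuits are composed, each gets fresh ancillas. The \emph{cone} of an operator $D$ consists of the gates linked to the registers of $D$ by a chain of overlapping gates in increasing layers. Deleting all other gates does not change $\|D\sC\psi\|$.

\begin{theorem}\label{thm:cool}
There is a local family of circuits $\sU_W$ for the sets $W\subseteq V$ such that, for all $\psi$,
\[
\cE_W(\sU_W\psi)\le\tfrac1{10}\cE_W(\psi)\quad\text{and}\quad
\cE_W(\sU_W^\top\psi)\le\tfrac1{10}\cE_W(\psi).
\]
The circuits are computable in polynomial time. Their gates come from a finite set of matrices with algebraic entries, which depends only on $q$.
\end{theorem}

We prove this in Section~\ref{sec:decay}. Write $\sU=\sU_V$, let $\cA$ be its ancilla space, with one register per vertex, and let $\sT:\cH\to\cH\otimes\cA$ be the isometry $\psi\mapsto\sU(\psi\otimes e_0)$.

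\section{Algorithm}\label{sec:alg}
Let $N=2^\Lambda$ be the least power of two that exceeds both $n/\varepsilon$ and a large constant. We work to accuracy $\eta=N^{-\alpha}$ for a large constant $\alpha$. We use three cutoffs $\Lambda\le K_1\le K_2\le K_3=O(\Lambda)$, chosen in Section~\ref{sec:proof}.

\paragraph{Records.}
On $V\times\mathbb Z$, use the metric $\min\{\Lambda,\ \mathrm{dist}(u,v)+|s-t|\}$. Let $\ell(S)$ be the length of a shortest closed tour through $S$, with $\ell(\emptyset)=0$. For $S\subseteq V$, put $\ell(S)=\ell(S\times\{0\})$. The function $\ell$ is monotone. Adding a point at distance $d$ from $S$ raises it by at most $2d$, and $\ell(S\cup S')\le\ell(S)+\ell(S')+2\Lambda$.

The basis vectors $e_z$ of $\cA^{\otimes t}$ are called \emph{records}. The support of $z$ is the set of points of $V\times[t]$ with a nonzero label, and $\ell(z)=\ell(\supp z)$. Let $\Pi_k$ project onto the records with $\ell(z)\le k$. For $t\le N$, a step of length $d$ in a tour has at most $C^d$ possible endpoints. So there are at most $N^2e^{O(k)}$ such records, and we can list them efficiently.

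\paragraph{Tables.}
Identify $\mathbb R^q$ with a tensor power of $\mathbb R^2$. The \emph{generators} are the matrices $\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$ and $\bigl(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\bigr)$, acting on a single factor $\mathbb R^2$ of $\cH$. Their ordered products form a basis of the operators on $\cH$. The \emph{relations} are the polynomials $a^3-a$ and $ab\pm ba$ for generators $a\ne b$, with the sign that makes them vanish.

Expand an operator $O$ on boundedly many registers in ordered products, with matrix coefficients on any ancillas. Write the identity as $a^2$ for a generator $a$ at these registers, so that there is no constant term. For a tuple $\bB=(\bB_a)$ of matrices indexed by the generators, $O(\bB)$ denotes the value of this polynomial at $\bB$.

Let $\bU$ apply $\sU$ successively to the $K_2$ ancilla layers of $\cH\otimes\cA^{\otimes K_2}$, and let $\cF=\Pi_{K_2}\cA^{\otimes K_2}$. Define
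\[
\Theta:\cF\to\cH,\qquad \Theta x=(1\otimes e_0^\top)\,\bU^\top(\Omega\otimes x),
\qquad\bM_a=\Theta^\top a\,\Theta .
\]
We call $\bM$ the \emph{table} of the active edge set. Its size is polynomial in $N$.

If no edge is active, then $\Omega=\bigotimes_v\Omega_v$. In this case we let the cooling circuit have one gate at each vertex $v$, which exchanges $\Omega_v^\perp\otimes e_0$ with $\Omega_v\otimes(\text{a copy of }\Omega_v^\perp\text{ in }e_0^\perp)$. It removes all energy, and each entry of the table is an explicit product over the vertices. The algorithm starts from this table.

\paragraph{Clipping.}
Fix a large odd constant $m$. Let $\cl$ be the odd polynomial with $\cl(\sin y/\sin\frac{\pi}{2m})=\sin my$. Then $\cl(1)=1$, and $|\cl|\le1$ on an interval around $0$ that is as long as we wish. For a matrix $Y$, define $\cl(Y)$ by replacing $y^{2j+1}$ with $Y(Y^\top Y)^j$. This fixes orthogonal matrices and maps matrices of bounded norm to contractions.

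Let $F_a$ be the polynomial obtained by applying $\cl$ to the symmetric part of the polynomial of $\sU(a\otimes1)\sU^\top$. It involves only generators near $a$, and its coefficients act on $\cA$. It maps tuples of symmetric contractions to symmetric contractions. Its value at the generators is $\sU(a\otimes1)\sU^\top$, which satisfies
\begin{equation}\label{eq:inter}
F_a\sT=\sT a,\qquad\sT^\top F_a=a\sT^\top .
\end{equation}

\paragraph{Activating an edge.}
The procedure receives an approximate table $\bA$ and an inactive edge $uv$. Below, $h_w$, $F_a$ and $\bU$ refer to the \emph{new} active set.
\begin{enumerate}
\item \textbf{Marginal.} Let $I$ be the diagonal operator $\mathbf 1[\sigma_u\ne\sigma_v]$. Output $\hat p=\ip{e_0}{I(\bA)e_0}$, and set $\omega_0=I(\bA)e_0/\sqrt{\hat p}$.
\item \textbf{Correction.} Consider the \emph{residuals} $\Pi_{K_1}R(\bB)\Pi_{K_1}$, for all relations $R$, and $\Pi_{K_1}h_w(\bB)\omega$, for all $w\in V$. Find symmetric contractions $\bB_a$ on $\cF$ and $\omega\in\cF$ such that
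\[
\|\bB_a-\bA_a\|\le N\eta,\qquad\|\omega-\omega_0\|\le N\eta,
\]
and such that the first-order Taylor polynomial of each residual at $(\bA,\omega_0)$ has norm at most $N\eta^2$ at $(\bB,\omega)$. This is a convex program. Then normalize $\omega$.
\item \textbf{Extension.} Let $T=2\Lambda$ and $\bB^0=\bB$. For $0\le t<T$, compute the following matrices on $\cF\otimes\cA^{\otimes(t+1)}$, where the new ancilla layer is placed first:
\[
\bB_a^{t+1}=\Pi_{K_3}F_a(\bB^t)\Pi_{K_3}.
\]
\item \textbf{Read-out.} For each $a$, write $\bU(a\otimes e_0e_0^\top)\bU^\top=G_m\cdots G_1$. The factors are the gates of $\bU^\top$, the middle operator, and the gates of $\bU$. Replace each gate by
\[
\hat G_i=\Pi_{K_3}\cl(G_i(\bB^T))\Pi_{K_3},
\]
where $\Pi_{K_3}$ acts on the $K_2$ ancilla layers of $\bU$. Replace the middle operator by $\hat G_i=\bB_a^T\otimes e_0e_0^\top$. With $\bar\omega=\omega\otimes e_0\in\cF\otimes\cA^{\otimes T}$, return the table $\bA'$ given by
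\[
\ip{x'}{\bA'_ax}=\ip{\bar\omega\otimes x'}{\hat G_m\cdots\hat G_1(\bar\omega\otimes x)}\qquad(x,x'\in\cF).
\]
\end{enumerate}
Superscripts $t$ and $T$ on $\bB$ are indices; transposition is always written $\top$. The next lemma is proved in Section~\ref{sec:proof}.

\begin{lemma}\label{lem:update}
The parameters can be chosen so that the following holds. If every $\bA_a$ is within $\eta$ of the old table in operator norm, then $|\hat p-p|=O(\eta)$, and every $\bA'_a$ is within $\eta/2$ of the new table.
\end{lemma}

\section{Bounds}\label{sec:bounds}
In this section we assume Theorem~\ref{thm:cool} and show that long records have small weight.

Let $n_u$ project onto the nonzero labels of the ancilla at $u$. Fix a constant $\rho$ with two properties. First, $h_u$ and the cones of $h_u$ and $n_u$, in both $\sU$ and $\sU^\top$, lie in $\Ball(u,\rho/2)$. Second, the gates of these cones are the same in every $\sU_W$ with $W\supseteq\Ball(u,\rho)$.

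A set $S\subseteq V$ is \emph{sparse} if its points are more than $\rho$ apart. All sums over $S$ in this section run over sparse sets. We write $h_S=\prod_{u\in S}h_u$, and similarly for other operators. A positive weight $w$ on subsets of $V$ is \emph{admissible} if it is increasing and $w(S\cup\{u\})\le2w(S\cup\{v\})$ whenever $\mathrm{dist}(u,v)\le\rho$. Fix $c>0$ with $e^{2c\rho}\le2$. Then $w(S)=e^{c\ell((S\times\{t\})\cup\Gamma)}$ is admissible for all $t$ and all finite $\Gamma\subseteq V\times\mathbb Z$.

\begin{proposition}\label{prop:step}
There are constants $b,\lambda_0\in(0,1)$ and $\kappa_*\ge1$ for which the following holds, with $p_u=h_u+bn_u$. Either let $\sC$ be $\sU$ or $\sU^\top$ and $\kappa=1/50$, or let $\sC$ be an initial part of one of these circuits and $\kappa=\kappa_*$. Then for admissible $w$ and $0<\lambda\le\lambda_0$,
\[
\sum_S\lambda^{|S|}w(S)\ip{\sC\psi}{p_S\sC\psi}\le\sum_S(2e\kappa\lambda)^{|S|}w(S)\|h_S\psi\|^2 .
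\]
\end{proposition}
\begin{proof}
Define $\tilde p_u$ on $\cH$ by $\ip\psi{\tilde p_u\psi}=\ip{\sC\psi}{p_u\sC\psi}$. It acts on $\Ball(u,\rho/2)$ and annihilates vectors that are cold there. By Lemma~\ref{lem:gap}, $\tilde p_u\preceq C\sum_{v\in\Ball(u,\rho)}h_v$. For a suitable $\kappa=\kappa_*$ we thus have
\begin{equation}\label{eq:loc}
\sum_{u\in A}\tilde p_u\preceq\kappa\sum_{v\in A^+}h_v\qquad\text{for all }A\subseteq V,
\end{equation}
where $A^+$ is the $\rho$-neighborhood of $A$. For a full circuit, Theorem~\ref{thm:cool} with $W=A^+$ bounds the contribution of the $h_u$ with coefficient $1/100$. The contribution of the $bn_u$ has coefficient $O(b)$. So \eqref{eq:loc} then holds with $\kappa=1/50$, if $b$ is small. Integrating \eqref{eq:loc} over the superlevel sets of $u\mapsto w(S\cup\{u\})$ gives
\begin{equation}\label{eq:wloc}
\sum_{u\in V}w(S\cup\{u\})(2\kappa h_u-\tilde p_u)\succeq0 .
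\end{equation}

For $0\le s\le1$, let $k_u=(1-s)\tilde p_u+2\kappa sh_u$ and $\Phi(s)=\sum_S(\lambda e^s)^{|S|}w(S)\ip\psi{k_S\psi}$. The cones at the points of a sparse set are disjoint, so the claim is that $\Phi(0)\le\Phi(1)$. Now $\Phi'(s)$ is the sum over $S$ of $(\lambda e^s)^{|S|}$ times the quadratic form of
\[
|S|w(S)+\lambda e^s\sum_{u:\ \mathrm{dist}(u,S)>\rho}w(S\cup\{u\})(2\kappa h_u-\tilde p_u)
\]
at $k_S^{1/2}\psi$. By \eqref{eq:wloc}, the inner sum is at least $-C|S|w(S)$. Hence $\Phi'\ge0$ if $\lambda_0$ is small.
\end{proof}

We will repeatedly use the following \emph{deletion argument}. Suppose that $w(S\cup Z)=w(S)$ for all $S$. Delete from $S$ all points within distance $\rho$ of $Z$. Each deletion changes $w$ by a factor of at most $2$, and there are at most $C^{|Z|}$ possible deleted sets. So a sum as on either side of the proposition, with parameter at most $1$, is at most $C^{|Z|}$ times its restriction to sets $S$ at distance more than $\rho$ from $Z$.

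For $\Gamma\subseteq V$ with $|\Gamma|\le2$, define
\[
|\psi|_{\lambda,\Gamma}^2=\sum_S\lambda^{|S|}e^{c\ell(S\cup\Gamma)}\|h_S\psi\|^2,\qquad|\psi|_\lambda=|\psi|_{\lambda,\emptyset}.
\]

\begin{proposition}\label{prop:norm}
The following hold uniformly for $0<\lambda\le\lambda_0$.
\begin{enumerate}[(a)]
\item $|\sT\psi|_{\lambda,\Gamma}\le|\psi|_{\lambda/2,\Gamma}$.
\item If $\Gamma'$ and the color registers of $O$ lie within bounded distance of $\Gamma\ne\emptyset$, then $|O\psi|_{\lambda,\Gamma'}\le C\|O\|\,|\psi|_{\lambda,\Gamma}$.
\item Changing $\Gamma$, or activating one edge, changes the norm by a factor of at most $N^{O(1)}$.
\item If $\lambda\le N^{-2}$, then $|\psi|_{\lambda,\Gamma}\le N^{O(1)}\|\psi\|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (a) follows from Proposition~\ref{prop:step}. For (b), add the vertices of $O$ to $\Gamma'$ and apply the deletion argument. The remaining $h_S$ commute with $O$, and the tour lengths exceed $\ell(S\cup\Gamma)$ by at most a constant. Part (c) is similar: tour lengths change by $O(\Lambda)$, and only the $h_v$ near the edge change. For (d), use $e^{c\ell(S\cup\Gamma)}\le N^{|S|+1}$ and $(1+1/N)^n\le e$.
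\end{proof}

\begin{proposition}\label{prop:tail}
Let $C_*=4e\kappa_*$, and let $\lambda\le\lambda_0/C_*$ be a positive constant. There is a constant $c'\in(0,1)$ with the following property. Let $\Psi$ arise from $\psi\otimes e_z$ by applying $\sU$ or $\sU^\top$ to consecutive ancilla layers, in increasing or decreasing order. The last circuit may be incomplete. Then for all $k$,
\[
|\Psi|_\lambda+e^{c'k}\|(1-\Pi_k)\Psi\|\le e^{O(\ell(z)+\Lambda)}\,|\psi|_{C_*\lambda}.
\]
\end{proposition}
\begin{proof}
Number the layers in the order of use, and let $\Psi_t$ be the vector after $t$ circuits. For a small constant $\nu>0$ and $\lambda\le\lambda'\le\lambda_0$, put
\[
\Phi_t(\lambda')=\sum_{Q}\sum_S\nu^{|Q|}\lambda'^{|S|}\,e^{c\ell((S\times\{t\})\cup Q\cup\supp z)}\,\|h_Sn_Q\Psi_t\|^2 .
\]
Here $Q$ runs over the subsets of $V\times[t]$ that are sparse in each layer.

Fix the part of $Q$ in the layers before $t$; its projection commutes with the $t$th circuit. Let $Q_t$ be the part in layer $t$. Deleting the points of $S$ within distance $\rho$ of $Q_t$ costs a factor $C^{|Q_t|}$. If $C\nu\le b\lambda$, what remains is bounded by a sum of terms $p_{S\cup Q_t}$ as in Proposition~\ref{prop:step}.

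Next, let $Z_t$ be the support of $z$ in layer $t$, and delete the points near $Z_t$ at cost $C^{|Z_t|}$. The remaining cones meet only ancillas that start in state $e_0$, so Proposition~\ref{prop:step} applies. Finally, moving $S$ from layer $t$ to layer $t-1$ costs at most $2^{|S|}$.

For a complete circuit we obtain $\Phi_t(\lambda')\le C^{|Z_t|}\Phi_{t-1}(\lambda')$, since $4e/50<1$. For the last circuit we obtain $\Phi_t(\lambda)\le C^{|Z_t|}\Phi_{t-1}(C_*\lambda)$. As $\sum_t|Z_t|\le\ell(z)+1$, the final value $\Phi_t(\lambda)$ is at most $e^{O(\ell(z)+\Lambda)}|\psi|_{C_*\lambda}^2$.

The terms with $Q=\emptyset$ bound $|\Psi|^2_\lambda$. For the tail, consider the terms with $S=\emptyset$ and a record $y$ occurring in $\Psi$. Let $Q$ be a maximal subset of $\supp y\cap(V\times[t])$ that is sparse in each layer. Then $\ell(y)\le\ell(Q\cup\supp z)+C|Q|$. The squared amplitude of $y$ receives weight at least
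\[
\max\bigl\{(1+\nu)^{|Q|},\ \nu^{|Q|}e^{c\ell(Q\cup\supp z)}\bigr\}\ge e^{2c'\ell(y)}.
\]
Here we use the first entry when $|Q|/\ell(y)$ exceeds a small constant, and the second otherwise.
\end{proof}

From now on $\lambda=\lambda_0/C_*^2$. We take $c'$ small enough for the three parameters $\lambda/C_*$, $\lambda$ and $C_*\lambda$. Put $\bar\Pi_k=\Omega\Omega^\top\otimes\Pi_k$.

\begin{theorem}\label{thm:bounds}
There is a constant $C_2$ such that the following hold.
\begin{enumerate}[(a)]
\item $\|(1-\Pi_k)\sT^t\psi\|\le N^{O(1)}e^{-c'k}|\psi|_\lambda$. If $k\le t$, the same holds with $\bar\Pi_k$ in place of $\Pi_k$.
\item Let $k\ge\Lambda$ and let $x\in\Pi_k\cF$ be a unit vector. Then $|\Theta x|_\lambda\le e^{C_2k}$. Moreover, each vector $\Psi=G_i\cdots G_1(\Omega\otimes x)$ from Step 4 satisfies
\[
|\Psi|_\lambda+e^{c'K_3}\|(1-\Pi_{K_3})\Psi\|\le e^{C_2k}.
\]
\end{enumerate}
\end{theorem}
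\begin{proof}
For (a), take $z=0$ in Proposition~\ref{prop:tail}. Lemma~\ref{lem:gap} and Theorem~\ref{thm:cool} also give $\|(1-P_V)\sT^t\psi\|\le C\sqrt n\,10^{-t}\|\psi\|$.

For (b), expand $x$ in $e^{O(k)}$ records and apply Proposition~\ref{prop:tail} to $\bU^\top$, with $\psi=\Omega$ and parameter $C_*\lambda$. This covers the first half of the product and gives $|\Theta x|_{C_*\lambda}\le e^{O(k)}$. For the second half, apply the proposition to $\bU$ with $\psi=a\Theta x$ and $z=0$, using Proposition~\ref{prop:norm}(b,c).
\end{proof}

\section{Energy Decay}\label{sec:decay}
We now prove Theorem~\ref{thm:cool}. The induction needs external fields on a set $X\subseteq V$ whose points are more than $r_0$ apart. The constant $r_0>2r$ is chosen in Lemma~\ref{lem:fieldgap}.

A \emph{system} is a set $W$ together with a \emph{field} $\phi_x$ for each $x\in W\cap X$. A field is a nonnegative unit vector in $\mathbb R^q$, and it may depend on the colors of $N(x)\setminus W$. It must be supported on the colors of $L(x)$ that these neighbors do not exclude. It is \emph{uniform} if it is constant on all those colors. A vector is \emph{valid at $x$} if it is supported on colorings with $\phi_x(\sigma_x)>0$.

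A set $B\subseteq W$ is \emph{closed} if it contains $N(x)\cap W$ for each $x\in B\cap X$. A closed set is again a system. For closed $B$, we define $\Omega^\tau_B$ and $P_B$ as before, but give $\sigma$ the amplitude $\prod_{x\in B\cap X}\phi_x(\sigma_x)$ before normalizing. We replace each $B_v$ by its closure, so that $h_v$ acts inside $\Ball(v,r)$. Gates and circuits are defined as before, with closed sets $B$. In a local family, a gate may also depend on the fields within bounded distance. A system has \emph{gap $\gamma$} if $\cE_W(\psi)^2\ge\gamma\|(1-P_W)\psi\|^2$ for all $\psi$. All bounds below are uniform in the fields.

Let $B\ni x$ be closed. We can give $x$ any color that its neighbors outside $W$ permit, and then recolor $N(x)\cap W$ greedily. If $\phi_x$ is uniform, each such color therefore has probability at least a constant $c_0>0$, given the colors outside $B$. For a general field it follows that
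\begin{equation}\label{eq:marg}
c_0\,\phi_x(i)^2\le\Pr[\sigma_x=i\mid\text{colors outside }B]\le c_0^{-1}\phi_x(i)^2 .
\end{equation}

A \emph{local seminorm} has the form $\cD(\psi)=(\sum_v\|D_v\psi\|^2)^{1/2}$, where $D_v$ has bounded norm and acts on registers within bounded distance of $v$. We allow $D_v$ to append ancillas. We call $\cD$ \emph{standard} if each $D_v$ is a contraction on the color registers in $\Ball(v,r)$.

\subsection{Two elementary estimates}
\begin{lemma}\label{lem:orth}
Let $k_v$ be projections and $D_v$ contractions, acting in $\Ball(v,r)$. Let $P$ project onto the common kernel of the $k_v$, and suppose that $\sum_vk_v\succeq\gamma(1-P)$. If $P\chi=\chi$, then
\[
\Bigl\|(1-P)\sum_vD_v^\top D_v\chi\Bigr\|\le C\gamma^{-1/2}\cD(\chi).
\]
\end{lemma}
\begin{proof}
The square of the left side is at most $\gamma^{-1}\sum_u\|k_u\sum_vD_v^\top D_v\chi\|^2$. Since $k_u\chi=0$, only vertices $v$ within distance $2r$ of $u$ contribute. Now apply the Cauchy--Schwarz inequality.
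\end{proof}

Suppose that a closed set $B\subseteq W$ has gap $\gamma$, and let $\chi=P_B\chi'$. Then $\chi'-\chi$ is orthogonal to the range of $P_B$, so the lemma gives
\begin{equation}\label{eq:proj}
\cE_W(\chi)^2\le\sum_v\ip{h_v\chi}{h_v\chi'}+C\gamma^{-1/2}\,\cE_W(\chi)\,\|\chi'-\chi\|.
\end{equation}
As $\|\chi'-\chi\|\le\gamma^{-1/2}\cE_W(\chi')$, we obtain
\begin{equation}\label{eq:proj2}
\cE_W(P_B\chi')\le C(\gamma)\,\cE_W(\chi').
\end{equation}

\begin{lemma}\label{lem:stab}
Suppose that all closed subsets of $W$ have a constant gap. Let $\sC$ be a circuit for $W$, and let $\cD,\cD'$ be local seminorms on the color registers.
\begin{enumerate}[(a)]
\item $|\cD(\sC\psi)-\cD(\psi)|\le C\cE_W(\psi)$.
\item Suppose that $\sC$ halves $\cE_W$, and that $\cD\le\cD'$ on $W$-cold vectors. Then $\cD\le\cD'+C\cE_W$ on all vectors. This remains true within a subspace defined by conditions on the colors outside $W$.
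\end{enumerate}
The constants depend on the bounds for $\sC$, $\cD$ and $\cD'$.
\end{lemma}
\begin{proof}
The cone of $D_v$ moves $\psi\otimes e_0$ by at most $2\sum_B\|(1-P_B)\psi\|$, where $B$ runs over the sets attached to its gates. Apply the gap to each $B$ and take the $\ell^2$ norm over $v$. This proves (a).

For (b), apply $\sC$ repeatedly. By (a), both seminorms change by at most $C\cE_W(\psi)$ in total, while the distance to the cold subspace tends to zero.
\end{proof}

\subsection{Resampling balls}
Let $k\ge2$, and let $Y\subseteq W\cap X$ have points more than $6r(k+1)$ apart. Let $S_y$ be the closure of $\Ball(y,3rk)\cap W$.

Fix the colors outside $S_y$, and let $p$ be the resulting law of $\sigma_y$. The vectors that are valid at $y$ and $(S_y\setminus\{y\})$-cold form a space with one unit basis vector for each color in $\supp\phi_y$. In these coordinates the $S_y$-cold vector is $\sqrt p$. The \emph{ball gate} exchanges $\xi\otimes e_0$ with $\sqrt p\otimes\xi$ for $\xi\perp\sqrt p$, storing $\xi$ in the nonzero labels of an ancilla. It fixes the orthogonal complement of these two subspaces. The ball gates form a circuit $\sS=\sS^\top$ for $W$.

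\begin{lemma}\label{lem:ball}
Suppose that, for each $y\in Y$, all closed subsets of $S_y$ have gap $\gamma$ once $\phi_y$ is made uniform. If $\psi$ is $(W\setminus Y)$-cold and valid on $Y$, then
\[
\cE_W(\sS\psi)\le C(\gamma)\,k^{-1/2}\,\cE_W(\psi).
\]
\end{lemma}
\begin{proof}
Each $h_v$ overlaps at most one ball gate, and $h_v\sS\psi=0$ if it overlaps none. So it suffices to bound the terms overlapping the gate at $y$ by $C(\gamma)k^{-1}\|h_y\psi\|^2$. For this we may fix the colors of $Y\setminus\{y\}$ and of $V\setminus W$, and assume that $Y=\{y\}$.

Then $\psi=g(\sigma_y)\Omega_W^\tau$ for a vector-valued function $g$. Also $\sS\psi=F\,\Omega_W^\tau$, where
\[
F=\Bigl(\bar g,\ \bigl(\sqrt{p_i}\,(g(i)-\bar g)\bigr)_i\Bigr),\qquad\bar g=\sum_ip_ig(i),
\]
is a function of the colors outside $S_y$.

Let a superscript $\circ$ denote the system with uniform field at $y$, and put $\pi_i=\phi_y(i)^2$. Then $p_i\propto\pi_ip_i^\circ$, with $p_i^\circ\ge c_0$ on the support of $\pi$. Hence $F$ is a Lipschitz function of $p^\circ$ with constant $C\sqrt{\Var_\pi g}$. By \eqref{eq:marg}, this is at most $C\|h_y\psi\|$.

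If $y\in B_v$, then $\Var_{B_v}F=0$. Otherwise the two systems have the same conditional laws on $B_v$. Moreover, the density of the first system with respect to the second is at most $1/c_0$. It remains to prove, in the system $\circ$, that $\cE_W(p_i^\circ\Omega^{\tau}_W)^2\le C(\gamma)/k$.

For $1\le l\le k$, let $\chi_l$ be the projection of $\mathbf 1[\sigma_y=i]\Omega_W^\tau$ onto the vectors that are cold on the closure of $\Ball(y,3rl)\cap W$. Then $\chi_k=p_i^\circ\Omega_W^\tau$. The differences $\chi_l-\chi_{l+1}$ are orthogonal, so one of them has squared norm at most $1/(k-1)$. For this $l$ and each $v$, either $h_v\chi_l=0$ or $h_v\chi_{l+1}=0$. Indeed, the first holds if $\mathrm{dist}(v,y)>3rl+r+1$, and the second holds otherwise. Thus \eqref{eq:proj} gives $\cE_W(\chi_{l+1})\le C(\gamma)k^{-1/2}$. By \eqref{eq:proj2}, a bound of the same form holds for $\chi_k$.
\end{proof}

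\begin{lemma}\label{lem:fieldgap}
There are constants $r_0$ and $\gamma>0$ such that every system has gap $\gamma$.
\end{lemma}
\begin{proof}
As in Lemma~\ref{lem:gap}, fix the colors outside $W$. We may restrict to vectors that violate no constraint involving $W$ and are valid on $Y=W\cap X$. Take $r_0=6r(k+1)$, and put $P'=P_{W\setminus Y}$ and $P''=\prod_yP_{S_y}$.

The set $W\setminus Y$ carries no field, and $S_y$ carries only the field at $y$. By Lemma~\ref{lem:gap}, both \eqref{eq:proj2} for $P'$ and Lemma~\ref{lem:ball} apply with gap $\gamma_0$. For $\psi=P'\psi$, the vector $P''\psi$ is the $e_0$ component of $\sS\psi$. For a large constant $k$ we therefore get $\cE_W(P'P''\psi)\le\frac14\cE_W(\psi)$.

A nonconstant function of $\sigma_Y$ has positive energy. Hence every eigenvalue of $P'P''P'$ on the complement of $\Omega_W^\tau$ is at most $1/4$. That is, $\|P''P'-P_W\|\le1/2$, and so
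\[
\|(1-P_W)\psi\|\le2\|(1-P')\psi\|+2\|(1-P'')\psi\|.
\]
Lemma~\ref{lem:gap} bounds the first term. For the second, use $1-P''\preceq\sum_y(1-P_{S_y})$, and let $\psi_1=P_{S_y\setminus\{y\}}\psi$. By \eqref{eq:marg}, $\|(1-P_{S_y})\psi_1\|\le C\|h_y\psi_1\|$. By Lemma~\ref{lem:gap}, $\|\psi-\psi_1\|^2\le C\sum_{v\in S_y}\|h_v\psi\|^2$. Together these give $\|(1-P_{S_y})\psi\|^2\le C\sum_{v\in S_y}\|h_v\psi\|^2$, and we sum over $y$.
\end{proof}

\subsection{Adding a layer}
A circuit $\sC$ for $W$ has \emph{rate $\kappa$} if $\cE_W(\sC\psi)\le\kappa\cE_W(\psi)$ for all $\psi$. It has \emph{gain $s$} if $\cD(\sC\psi)\le s(\cD(\psi)+\cE_W(\psi))$ for all $\psi$ and all standard $\cD$.

A set $V'$ is \emph{coolable} if there is a local family of circuits, one for each system with $W\subseteq V'$, such that these circuits and their transposes have rate $1/2$. It is \emph{$s$-coolable}, where $s\ge1$, if for every $\kappa>0$ there is such a family with rate $\kappa$ and gain $s$. Depth and range may depend on $\kappa$. In the next two lemmas, the bounds on the new circuits depend only on $q$, $s$, $\kappa$ and the bounds on the given circuits.

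The \emph{reset gate} at $x$ exchanges $e_i\otimes e_0$ with $e_{i_0}\otimes e_i$ for each color $i\notin\supp\phi_x$, where $i_0$ is the first color in $\supp\phi_x$. It is symmetric and makes every vector valid at $x$. A layer of reset gates has constant gain, by Lemma~\ref{lem:stab}(a).

\begin{lemma}\label{lem:layer}
For every $s$ there is $k=k(s)$ with the following property. If $V'$ is $s$-coolable and the points of $Y\subseteq X\setminus V'$ are more than $6r(k+1)$ apart, then $V'\cup Y$ is coolable.
\end{lemma}
\begin{proof}
Let $W\subseteq V'\cup Y$, and let $\sC$ be the circuit for $W\setminus Y$ with rate $\kappa$ and gain $s$. Apply in turn the resets on $W\cap Y$, then $\sC$, the ball gates at $W\cap Y$, then $\sC$ again, and the resets again.

By Lemmas~\ref{lem:ball}, \ref{lem:fieldgap} and~\ref{lem:stab}(b), every vector that is valid on $W\cap Y$ satisfies
\[
\cE_W(\sS\psi)\le Ck^{-1/2}\cE_W(\psi)+C'\cE_{W\setminus Y}(\psi).
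\]
Here $C$ depends only on $q$, and $C'$ does not depend on $\kappa$. The whole circuit therefore has rate $O(s^2k^{-1/2}+sC'\kappa)$. Choose $k$ and then $\kappa$ to make this at most $1/2$. The transposed circuit has the same form.
\end{proof}

\subsection{Restoring the gain}
Lemma~\ref{lem:layer} alone cannot be iterated, because the gain grows with each layer and the layers would have to become ever sparser. The next lemma removes this obstacle.

\begin{lemma}\label{lem:gain}
There is a constant $C_1\ge1$, depending only on $q$, with the following property. If $V'$ is coolable and $V'\setminus X$ is $s$-coolable, then $V'$ is $C_1s$-coolable.
\end{lemma}
\begin{proof}
Fix a system with $W\subseteq V'$. We copy the colors of $W\cap X$ into ancillas, and then let the copies fade slowly while cooling conditionally on them.

\emph{The interpolation.} At each $x\in W\cap X$ place an ancilla, called the \emph{pointer}, with basis $e_0,e_1,\dots,e_q$. For $t\in[0,1]$ and a color $i$, let
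\[
d_i=\|(1-t)e_i+t\phi_x\|\in[2^{-1/2},1],\qquad u_i=\bigl((1-t)e_i+t\phi_x\bigr)/d_i .
\]
Let $O_t$ act on each pointer by the reflection that exchanges $e_0$ and $u_{\sigma_x}$.

For a pointer label $j\in\supp\phi_x$, let $\phi_x^{j,t}$ be the normalization of $i\mapsto((1-t)\mathbf 1[i=j]+t\phi_x(i))/d_i$. For any other label, let $\phi_x^{j,t}=\phi_x$. Each pointer configuration $\xi$ thus defines a system on $W$, with projections $h_v^{\xi,t}$. Put
\[
k_v(t)=O_t^\top\Bigl(\sum_\xi h_v^{\xi,t}\otimes e_\xi e_\xi^\top\Bigr)O_t,\qquad
\cK_t(\psi)=\Bigl(\sum_v\|k_v(t)\psi\|^2\Bigr)^{1/2}.
\]
Define $P_B(t)$ from $P_B$ in the same way, and write $P(t)=P_W(t)$. We note four facts.

\begin{enumerate}[(i)]
\item Each $k_v(t)$ acts in $\Ball(v,r)$, and $\sum_{v\in B}k_v(t)\succeq\gamma(1-P_B(t))$ for closed $B$. This follows from Lemma~\ref{lem:fieldgap}.
\item The first two derivatives of $P_B(t)$ are bounded in terms of $|B|$. Indeed, the fields $\phi_x^{j,t}$ have bounded derivatives. The unnormalized cold vectors have norm at least $1$, because every choice of valid colors on $B\cap X$ extends to $B$.
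\item $P_B(t)$ fixes each $B$-cold vector whose pointers in $B$ are in state $e_0$. This follows from the identity
\[
\phi_x(i)\,u_i(j)=\phi_x(j)\,\bigl((1-t)\mathbf 1[i=j]+t\phi_x(i)\bigr)/d_i .
\]
\item $\cK_1=\cE_W$. Also $\cK_0(\psi)\le C\cE_{W\setminus X}(\psi)$, if $\psi$ is valid on $W\cap X$ and all its pointers are in state $e_0$. Indeed, at $t=1$ the fields are the original ones, and $O_1$ does not depend on the colors in $W$. At $t=0$ the pointers copy and pin the colors of $W\cap X$, so $\|k_v(0)\psi\|\le\|(1-P_{B_v\setminus X})\psi\|$ for such $\psi$.
\end{enumerate}

Let $\sC_t$ be the given circuit of rate $1/2$ for the fields $\phi^{\xi,t}$, controlled by the pointers and conjugated by $O_t$. It halves $\cK_t$. Since the given family is local, $\sC_t$ has bounded depth and range. Each of its gates fixes the range of some bounded $P_B(t)$ when the ancillas other than the pointers are in state $e_0$. By (iii), these are gates for the original system. The proof of Lemma~\ref{lem:stab} applies to $\sC_t$ and $\cK_t$, with seminorms that may also act on the pointers. When we compose the circuits $\sC_t$, they share the pointers, and all their other ancillas are fresh.

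Fix a standard $\cD$. Let $n_x$ project onto the nonzero labels of the pointer at $x$, and put
\[
\cN(\psi)^2=\cD(\psi)^2+\cE_W(\psi)^2+\sum_x\|n_x\psi\|^2=\ip\psi{H\psi}.
\]
By (ii) and (iii),
\begin{equation}\label{eq:kdot}
\cK_t(\psi)\le C\cN(\psi),\qquad\sum_v\|\dot k_v(t)\psi\|^2\le C\cN(\psi)^2 .
\end{equation}

\emph{One small step.} We claim that there are $m$, $\delta_0$ and $C'$ such that, for all $m'\ge m$ and $\delta\le\delta_0$,
\begin{equation}\label{eq:slow}
\cN(\sC_{t+\delta}^{m'}\psi)\le(1+C_0\delta)\,\cN(\psi)+C'\cK_t(\psi).
\end{equation}
The point is that $C_0$ depends only on $q$, although $m$, $\delta_0$ and $C'$ may depend on the given circuits.

Suppose first that $m'=m$ and $P(t)\psi=\psi$. For each gate $g$ of $\sC_{t+\delta}^m$, with attached set $B$, solve
\[
\dot R_u=[\dot P_B(u),P_B(u)]\,R_u,\qquad R_{t+\delta}=1 .
\]
The map $R_u$ is local and orthogonal, and $R_uP_B(t+\delta)R_u^\top=P_B(u)$. Replace $g$ by $R_ugR_u^\top$. This gives isometries $\sT_u$, for $t\le u\le t+\delta$, such that $\sT_{t+\delta}\psi=\sC^m_{t+\delta}\psi$ and $\sT_uP(u)=P(u)\otimes e_0$.

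Differentiating the last identity at $u=t$ gives
\[
\dot\sT\psi=\dot P\psi\otimes e_0-\sT_t\dot P\psi .
\]
This vector has norm at most $2\|\dot P\psi\|$. It is orthogonal to $(\operatorname{range}P(t))\otimes e_0$, because $P\dot PP=0$. From $k_vP=0$ we get $k_v\dot P\psi=-\dot k_v\psi$. So $\|\dot P\psi\|\le C\cN(\psi)$, by (i) and \eqref{eq:kdot}. Let $f(u)=\cN(\sT_u\psi)^2$. Applying Lemma~\ref{lem:orth} to the three parts of $H$, we obtain
\[
|f'(t)|=2\bigl|\ip{H\psi\otimes e_0}{\dot\sT\psi}\bigr|\le4\,\|(1-P(t))H\psi\|\,\|\dot P\psi\|\le C\cN(\psi)^2,
\]
where $C$ depends only on $q$.

To bound the Taylor remainder, evaluate the terms of $f$ at a vertex $v$ using only their cone. For all $u$, this cone fixes the vectors that are cold, with pointers in state $e_0$, on a large enough bounded ball around $v$. Let $\varrho_v$ be the distance from $\psi$ to that subspace. Then $\sum_v\varrho_v^2\le C_m\cN(\psi)^2$. The cone maps $\psi$ to
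\[
\psi\otimes e_0+(u-t)\psi_v+O_m\bigl((u-t)^2\varrho_v\bigr),\qquad\|\psi_v\|\le C_m\varrho_v .
\]
By the Cauchy--Schwarz inequality, $f(t+\delta)\le(1+C\delta+C_m\delta^2)\cN(\psi)^2$. For small $\delta_0$, Lemma~\ref{lem:stab}(b) now gives \eqref{eq:slow} for $m'=m$ and all $\psi$.

By Lemma~\ref{lem:stab}(a), all repetitions after the $m$th add at most $C''2^{-m}\cK_{t+\delta}(\psi)$, where $C''$ does not depend on $m$. By \eqref{eq:kdot}, $\cK_{t+\delta}\le\cK_t+C\delta\cN$. So we first choose $m$ with $C''2^{-m}\le1$, and then choose $\delta_0$. This proves \eqref{eq:slow}.

\emph{The circuit.} Fix $\delta\le\delta_0$ with $1/\delta$ an integer. The circuit $\sZ$ applies the resets on $W\cap X$, then a circuit for $W\setminus X$ with gain $s$ and rate $\kappa'$, and then $\sC_\delta^{m'},\sC_{2\delta}^{m'},\dots,\sC_1^{m'}$.

Let the input $\psi$ have its pointers in state $e_0$. After the first two stages, $\cN\le Cs\,\cN(\psi)$, and $\cK_0\le C\kappa'\cN(\psi)$ by (iv). After each later stage, the current $\cK_t$ is at most $C2^{-m'}$ times the previous value of $\cN$. For small $\kappa'$ and large $m'$, the last term in \eqref{eq:slow} is thus at most $\delta$ times the largest value of $\cN$ so far. Hence $\sZ$ has gain $Cs(1+(C_0+1)\delta)^{1/\delta}\le Ce^{C_0+1}s$. Taking $\cD=0$ and using $\cK_1=\cE_W$, we see that its rate is as small as we wish.

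It remains to handle the transpose. Let $\sC$ be the given circuit of rate $1/2$ for $W$. Apply $\sZ$, then $l$ copies of $\sC$, and then $\sZ^\top$, all with fresh ancillas. Choose the rate of $\sZ$ small in terms of the constant of Lemma~\ref{lem:stab}(a) for $\sC$ and $\sC^\top$. Then choose $l$ large in terms of that constant for $\sZ^\top$. The last two stages then increase the gain by at most $1$, and the rate is at most any prescribed $\kappa$. The transposed circuit has the same form, with $\sC^\top$ in place of $\sC$. All gates depend locally on the system.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cool}}
Greedily partition $V$ into boundedly many classes $X_1,X_2,\dots$, each with points more than $r_0$ apart. Suppose that $V_0=X_1\cup\dots\cup X_{j-1}$, without fields, is $s$-coolable. This is trivial for $j=1$.

Take $X=X_j$. Partition it into boundedly many layers that are sparse enough for Lemma~\ref{lem:layer} with gain $C_1s$. Add these layers to $V_0$ one at a time. Lemma~\ref{lem:layer} makes each enlarged set coolable. Its part outside $X$ is always $V_0$, so Lemma~\ref{lem:gain} makes it $C_1s$-coolable again.

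Thus $V_0\cup X_j$ is $C_1s$-coolable. With uniform fields, the projections $P_B$ are those of Section~\ref{sec:prelim}. By Lemma~\ref{lem:gap}, closing the blocks $B_v$ changes $\cE_W$ by at most a constant factor. So $V_0\cup X_j$, without fields, is $Cs$-coolable. After boundedly many classes we reach $V$, and we take rate $1/10$.

The construction uses boundedly many rational values of $t$. Each gate is obtained from a bounded neighborhood by arithmetic operations and square roots. Hence only finitely many gates occur, all with algebraic entries. Commuting gates are arranged in disjoint layers by greedily coloring bounded powers of $G$.\qed

\section{Proof of the Main Theorem}\label{sec:proof}
We write $x\lesssim y$ for $x\le N^{C}y$, where $C$ \emph{does not depend on $\alpha$}. Choose the cutoffs $K_i=O(\alpha\Lambda)$ successively, so that
\[
e^{-c'K_1}\le\eta^3,\qquad e^{C_2K_1-c'K_2}\le\eta^3,\qquad e^{-c'K_3}\le\eta^3\zeta,\quad\text{where }\zeta=e^{-C_2K_2}.
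\]
We assume that $N$ is large enough that $K_3\le N$.

For a polynomial $f$ and a tuple $\beta=(\beta_a)$ of operators on $\cH$, let $df(\beta)$ be the derivative of $f$ at the generators in the direction $\beta$. Errors in products are controlled by the following observation.

\begin{lemma}\label{lem:prod}
Let $J$ be an isometry, and let $G_i$ and $\hat G_i$ be contractions. Put $\psi_i=G_{i-1}\cdots G_1\psi$ and $\psi_i'=G_{i+1}^\top\cdots G_m^\top\psi'$. Suppose that $\|(\hat G_iJ-JG_i)\psi_i\|\le\delta$ and $\|(\hat G_i^\top J-JG_i^\top)\psi_i'\|\le\delta'$ for all $i$. Then $\|(\hat G_m\cdots\hat G_1J-JG_m\cdots G_1)\psi\|\le m\delta$, and
\[
\Bigl|\ip{\psi'}{(J^\top\hat G_m\cdots\hat G_1J-G_m\cdots G_1)\psi}-\sum_i\ip{\psi_i'}{(J^\top\hat G_iJ-G_i)\psi_i}\Bigr|\le m^2\delta\delta' .
\]
\end{lemma}
\begin{proof}
The difference in the first claim equals $\sum_i\hat G_m\cdots\hat G_{i+1}(\hat G_iJ-JG_i)\psi_i$. For the second claim, pair this sum with $J\psi'$ and apply the first claim to the transposes.
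\end{proof}

We use this with $\beta_a=J^\top\bB_aJ-a$ and norms satisfying Proposition~\ref{prop:norm}(b). If the generators have one-sided error $\|(\bB_aJ-Ja)\psi\|\le\delta|\psi|$, then a polynomial $f$ of bounded size satisfies
\begin{equation}\label{eq:poly}
\|(f(\bB)J-Jf)\psi\|\le C\delta|\psi|,\qquad
\bigl|\ip{\psi'}{(J^\top f(\bB)J-f-df(\beta))\psi}\bigr|\le C\delta^2|\psi'|\,|\psi| .
\end{equation}
Our norms come from inner products, so such bounds persist in the presence of additional tensor factors.

\begin{lemma}\label{lem:corr}
Under the hypothesis of Lemma~\ref{lem:update}, $|\hat p-p|=O(\eta)$ and Step 2 is feasible. For every solution, there is an isometry $J_0$ from $\cH$ into a space containing $\cF$ with $J_0\Omega=\omega$ and the following property. Extend $\bB_a$ by zero, and put $\beta^0_a=J_0^\top\bB_aJ_0-a$. Then for all generators $a$, relations $R$ and vertices $v$,
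\begin{gather}
\|(\bB_aJ_0-J_0a)\psi\|\lesssim\eta|\psi|_\lambda,\label{eq:one}\\
|\ip{\psi'}{dR(\beta^0)\psi}|\lesssim\eta^2|\psi'|_\lambda|\psi|_\lambda,\qquad
|\ip{\psi'}{dh_v(\beta^0)\Omega}|\lesssim\eta^2|\psi'|_\lambda.\label{eq:two}
\end{gather}
\end{lemma}
\begin{proof}
In this proof, $\Theta$, $\bM$, $\bar\Pi_k$ and $J=\sT^{K_2}$ belong to the old active set, whose cold vector is $\Omega^-$. The vector $\Omega$ and the $h_v$ belong to the new one. By Proposition~\ref{prop:norm}(c), we need not distinguish the two norms. Identify $\cF$ with $\Omega^-\otimes\cF$. Then $\Theta^\top=\bar\Pi_{K_2}J$ and $1-\Theta\Theta^\top=J^\top(1-\bar\Pi_{K_2})J$.

Let $f$ be a polynomial of bounded size without constant term, and let $x\in\Pi_{K_1}\cF$ be a unit vector. By Theorem~\ref{thm:bounds}, we can remove the factors $\Theta\Theta^\top$ from $f(\bM)x$ and from $f(\bM)\Theta^\top\Omega$ at a cost $\lesssim\eta^3$. For large $\alpha$ this gives
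\[
f(\bM)x=\Theta^\top f\,\Theta x+O(\eta^2),\qquad f(\bM)\Theta^\top\Omega=\Theta^\top f\,\Omega+O(\eta^2).
\]
Since $\Theta e_0=\Omega^-$ and $I\Omega^-=\sqrt p\,\Omega$, we get $\hat p=p+O(\eta)$ and $\omega_0=\Theta^\top\Omega+O(\eta)$. The point $(\bM,\Theta^\top\Omega)$ is within $O(\eta)$ of $(\bA,\omega_0)$ and has residuals $O(\eta^2)$. It is therefore feasible.

By Taylor's theorem, any solution has residuals $\lesssim\eta^2$. It also satisfies $\|\bB_a-\bM_a\|\lesssim\eta$ and $\|\omega-J\Omega\|\lesssim\eta$. Theorem~\ref{thm:bounds}(a) now gives \eqref{eq:one} with $J$ in place of $J_0$, as well as
\[
|\ip{J\psi'}{R(\bB)J\psi}|\lesssim\eta^2|\psi'|_\lambda|\psi|_\lambda,\qquad
|\ip{J\psi'}{h_v(\bB)\omega}|\lesssim\eta^2|\psi'|_\lambda .
\]
Let $J_0$ be $J$ followed by the plane rotation that takes $J\Omega$ to $\omega$. Then $\|J_0-J\|\lesssim\eta$, so \eqref{eq:one} holds. By the first part of \eqref{eq:poly}, the vectors $R(\bB)J\psi$, $R(\bB)^\top J\psi'$ and $h_v(\bB)\omega$ are of order $\eta$, up to the same factors. Hence the last two estimates also hold for $J_0$. The second part of \eqref{eq:poly} turns them into \eqref{eq:two}.
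\end{proof}

The linearization of Step 3, without truncation, is
\[
\beta_a^{t+1}=\sT^\top dF_a(\beta^t)\,\sT .
\]
The next lemma says that $\beta^T$ is nearly an infinitesimal change of basis. Its conclusion is in operator norm on all of $\cH$.

\begin{lemma}\label{lem:rigid}
There is an antisymmetric operator $\Xi$ on $\cH$ such that $\|\beta_a^T-[\Xi,a]\|\lesssim\eta^2$ for all $a$, and $\|\Xi\Omega\|\lesssim\eta^2$.
\end{lemma}
\begin{proof}
Let $\lambda_t=2^{-t}\lambda$. Let $\theta_t$ be the least number such that
\[
|\ip{\psi'}{dR(\beta^t)\psi}|\le\theta_t|\psi'|_{\lambda_t,\Gamma}|\psi|_{\lambda_t,\Gamma},\qquad
|\ip{\psi'}{dh_v(\beta^t)\Omega}|\le\theta_t|\psi'|_{\lambda_t,\{v\}}
\]
for all $R$, $v$, $\psi$ and $\psi'$, where $\Gamma$ is the set of vertices of $R$. Here we may use $a^2-1$ in place of $a^3-a$, because their derivatives differ by the factor $a$. By \eqref{eq:two}, $\theta_0\lesssim\eta^2$. We show that $\theta_{t+1}\le C\theta_t$.

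By \eqref{eq:inter}, every polynomial $f$ satisfies $df(\beta^{t+1})=\sT^\top d(f\circ F)(\beta^t)\sT$. The polynomial $R\circ F$ has bounded size, involves only generators near $\Gamma$, and vanishes at the generators. Sorting its monomials writes it as a bounded sum of terms $OR'O'$, where $R'$ is a relation and $O,O'$ are bounded and near $\Gamma$. The derivative of such a term is $O\,dR'(\beta^t)\,O'$. Proposition~\ref{prop:norm}(a,b) now gives the first bound at time $t+1$, with constant $C\theta_t$.

For the second bound, consider the local operator $\psi\mapsto\sU h_v\sU^\top(\psi\otimes e_0)$. It annihilates the vectors that are cold on a certain bounded ball $B$ around $v$. By Lemma~\ref{lem:gap}, it equals $\sum_{u\in B}O_uh_u$ for bounded local operators $O_u$. So the polynomial $(h_v\circ F)(1\otimes e_0)-\sum_uO_uh_u$ vanishes at the generators, and we treat it as before. Finally, $d(O_uh_u)(\beta^t)\Omega=O_u\,dh_u(\beta^t)\Omega$, since $h_u\Omega=0$. This gives the second bound.

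Thus $\theta_T\le C^{2\Lambda}\theta_0\lesssim\eta^2$. As $\lambda_T\le N^{-2}$, Proposition~\ref{prop:norm}(d) yields
\[
\|dR(\beta^T)\|\lesssim\eta^2,\qquad\|dh_v(\beta^T)\Omega\|\lesssim\eta^2 .
\]
Let $\Xi$ be the average of $dg(\beta^T)\,g^{-1}$ over all ordered products $g$ of distinct generators. Left multiplication by $a$ permutes these products up to sign, and sorting $ag$ takes $O(n)$ relations. Up to an error $\lesssim\eta^2$, the operator $\Xi$ is therefore the average of $(\beta_a^Tg+a\,dg(\beta^T))\,g^{-1}a$. This average is $\beta_a^Ta+a\Xi a$. Multiplying by $a$ gives $\|\beta^T_a-[\Xi,a]\|\lesssim\eta^2$.

Each $\beta_a^T$ is symmetric, so we may replace $\Xi$ by its antisymmetric part. Then $\|h_v\Xi\Omega\|\lesssim\eta^2$ for all $v$, and $\Xi\Omega\perp\Omega$. Lemma~\ref{lem:gap} gives $\|\Xi\Omega\|\lesssim\eta^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:update}]
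Let $J_t=(J_0\otimes1)\sT^t$, so that $J_T\Omega=\bar\omega$. Define
\[
\|\psi\|_{t,\Gamma}^2=|\psi|_{\lambda_t,\Gamma}^2+\zeta^2|\psi|_{\lambda,\Gamma}^2 .
\]
These norms satisfy Proposition~\ref{prop:norm}(b), and $\|\sT\psi\|_{t,\Gamma}\le\|\psi\|_{t+1,\Gamma}$. Let $\delta_t$ and $\delta'_t$ be the least numbers such that, for every generator $a$ with vertex set $\Gamma$,
\begin{align*}
\|(\bB_a^tJ_t-J_ta)\psi\|&\le\delta_t\|\psi\|_{t,\Gamma},\\
|\ip{\psi'}{(J_t^\top\bB_a^tJ_t-a-\beta_a^t)\psi}|&\le\delta'_t\|\psi'\|_{t,\Gamma}\|\psi\|_{t,\Gamma}.
\end{align*}
We have $\delta_0\lesssim\eta$ and $\delta_0'=0$. By Theorem~\ref{thm:bounds}(a) and the choice of $K_3$,
\[
\|(1-\Pi_{K_3})J_t\psi\|\le\eta^2\|\psi\|_{t,\Gamma}.
\]
So the two projections in Step 3 contribute $O(\eta^2)$ to either error. Applying \eqref{eq:poly} to $F_a$ at the vectors $\sT\psi$ and $\sT\psi'$ gives
\[
\delta_{t+1}\le C(\delta_t+\eta^2),\qquad\delta'_{t+1}\le C(\delta_t'+\delta_t^2+\eta^2).
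\]
Hence $\delta_T\lesssim\eta$ and $\delta'_T\lesssim\eta^2$.

Now consider Step 4, with unit vectors $x,x'\in\cF$. We apply Lemma~\ref{lem:prod} with $J=J_T\otimes1$, $\psi=\Omega\otimes x$ and $\psi'=\Omega\otimes x'$. There are $m=O(nK_2)\lesssim1$ factors. The sequence of factors is its own reversed transpose, so Theorem~\ref{thm:bounds}(b) covers both the $\psi_i$ and the $\psi_i'$. It shows that $\Pi_{K_3}$ changes each of them by at most $\eta^3$. Together with Proposition~\ref{prop:norm}(d) and the choice of $\zeta$, it also shows that their norms $\|\cdot\|_{T,\Gamma}$ are $\lesssim1$.

By \eqref{eq:poly}, the one-sided errors of the factors are therefore $\lesssim\eta$. Moreover, $\ip{\psi_i'}{(J^\top\hat G_iJ-G_i)\psi_i}$ differs from $\ip{\psi'_i}{dG_i(\beta^T)\psi_i}$ by $\lesssim\eta^2$, where $dG_i$ is the derivative of the polynomial used in Step 4. By Lemma~\ref{lem:rigid}, we may replace $dG_i(\beta^T)$ by $[\Xi,G_i]$. Let $\bM$ be the new table. Up to an error $\lesssim\eta^2$, we get
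\[
\ip{x'}{(\bA'_a-\bM_a)x}=\sum_i\ip{\psi_i'}{[\Xi,G_i]\psi_i}=\ip{\Omega\otimes x'}{[\Xi,G_m\cdots G_1](\Omega\otimes x)}.
\]
The right side has absolute value at most $2\|\Xi\Omega\|\lesssim\eta^2$. Thus $\|\bA_a'-\bM_a\|\le N^C\eta^2$, with $C$ independent of $\alpha$. For a large enough $\alpha$ this is at most $\eta/2$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:list} and~\ref{thm:main}]
Start from the table with no active edge, and activate the edges in turn. Output the product of $\prod_v|L(v)|$ and all the values $\hat p$. By Lemma~\ref{lem:update}, every table is accurate to within $\eta$, and every $\hat p$ has relative error $O(\eta)$. There are $O(n)$ edges, so the output is within a factor $1\pm\varepsilon$ of the correct count.

It remains to bound the running time. The stored matrices act on tensor products of at most three spaces, each spanned by records of length $O(\log N)$. They therefore have size $N^{O(1)}$. Each $F_a$ and each gate acts on boundedly many ancillas, and restricting a record does not increase its length. So the required entries can be computed in polynomial time.

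In Step 2, scaling the feasible point $(\bM,\Theta^\top\Omega)$ by $1-\eta^3$ shows that the feasible set contains a Euclidean ball of radius $\eta^3$. The ellipsoid method~\cite{GLS} thus finds a solution in polynomial time.

The rest of an update consists of normalizations by quantities bounded away from zero, and of polynomially many polynomial operations on matrices of bounded norm. Polynomially many bits of precision therefore keep the rounding error of the new table below $\eta/2$. The total running time is $N^{O(1)}=(n/\varepsilon)^{O_q(1)}$. Theorem~\ref{thm:main} is the case $L(v)=[q]$.
\end{proof}

\end{document}
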